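# Locality in infinite volume: thermodynamic limit and mass gap for Φ⁴ in the full subcritical regime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the vector Φ⁴ equation driven by a diffusion operator with no translation invariance, on a non-compact space of any spectral dimension $2\le d<4$. After a local mass renormalization the solution has an infinite volume limit for every coupling, and distant perturbations have an exponentially small effect on it. At weak coupling the Gibbs measures converge to a non-Gaussian field with a mass gap.

## 1. Introduction

Let $(X,\rho)$ be a metric space with compact closed balls and a Radon measure $\mu$. Let $H\ge0$ generate a regular conservative Dirichlet form with continuous heat kernel $p^X_t$. We assume that for some $\alpha>0$ and $\beta\ge2$, with $d:=2\alpha/\beta$, one has for $s,t\le1\le R$
$$
\begin{gathered}
\mu(B(x,s))\asymp s^{\alpha},\qquad \mu(B(x,R))\le Ce^{CR},\\
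c\,t^{-d/2}\mathbf 1_{\rho(x,y)\le ct^{1/\beta}}\le p_t^X(x,y)\le Ct^{-d/2}e^{-c(\rho(x,y)^\beta/t)^{1/(\beta-1)}}.
\end{gathered}\tag{H}
$$
This covers divergence form operators on $\mathbb R^3$ with measurable uniformly elliptic coefficients. It covers complete non-collapsed 3-manifolds with Ricci curvature bounded below, such as hyperbolic space. It also covers many unbounded fractals [Ba]. The product of two Vicsek sets of $\mathbb R^k$ has $d=4\log(2^k+1)/\log(3(2^k+1))$, which tends to the critical value $4$.

For a bounded open set $\Lambda$, let $L$ be $1+H$ with Dirichlet conditions on $\Lambda$, and set $P_t:=e^{-tL}$. For $\epsilon\in2^{-\mathbb N}$ we consider the $\mathbb R^{k_0}$-valued equation
$$
(\partial_t+L)\varphi=P_\epsilon\big(-|u|^2u+\ell(x)u\big)+\sqrt{2\lambda}\,\xi+h,\qquad u:=P_\epsilon\varphi.\tag{1.1}
$$
Here $\xi$ is spacetime white noise and $h$ is a bounded force. For $h=0$ it is reversible [DZ] with respect to
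$$
\nu_{\epsilon,\Lambda}(d\varphi)\propto\exp\Big(-\frac1\lambda\int_\Lambda\Big(\frac{|u|^4}4-\ell\,\frac{|u|^2}2\Big)d\mu\Big)\,\mathcal N(0,\lambda L^{-1})(d\varphi).
$$
After rescaling $\varphi$ by $\sqrt\lambda$, the parameter $\lambda$ is the usual coupling constant.

Bailleul & Bruned [BB] showed that, without translation invariance, renormalized equations remain local, with counterterms that are functions. Broux, Singh & Steele [BSS] proved convergence of the corresponding models. Compact manifolds are treated in [HS, BDFT]. Chen & Yang [CY] treat compact spaces satisfying (H) in the Wick regime, which requires $d<14/5$.

On a non-compact space the noise is arbitrarily large somewhere. Locality of the *equation* then does not imply that the *solution* is insensitive to what happens far away, and this second form of locality is the one a field theory needs. For flat $\Phi^4_3$ it is known from cluster expansions [FO] and from the work of Duch, Hairer, Yi & Zhao [DHYZ]. In the full subcritical regime, Duch, Gubinelli & Rinaldi [DGR] construct subsequential limits of the fractional model and leave their uniqueness open. Duch & Gubinelli [DG] obtain a mass gap for a fractional model in the Wick regime.

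For $s>0$, for $g$ bounded with bounded support, and for $\omega\in C_c^\infty(\mathbb R)$, write
$$
\varphi(t;s,g):=\langle\varphi(t),P_sg\rangle,\qquad\varphi(\omega;s,g):=\int\omega(t)\,\varphi(t;s,g)\,dt .
$$

**Theorem 1.1.** *Assume (H) and $2\le d<4$. There are bounded deterministic functions $\ell=\sum_{1\le i\le 2/(4-d)}\lambda^i\ell^i_{\epsilon,\Lambda}$ with the following properties.*

**1.** *Let $\lambda>0$ be arbitrary, let $h$ be deterministic, and start (1.1) from $0$ at time $0$. Then $\varphi(\omega;s,g)$ converges in probability as $\epsilon\to0$, and the limit converges in $L^1$ as $\Lambda\uparrow X$. The resulting process $\varphi^h$ does not depend on the exhausting sequence. There are $c,\varkappa>0$ such that for $|h|,|h'|\le1$*
$$
\mathbb E\big|(\varphi^h-\varphi^{h'})(\omega;s,g)\big|\le C_s\|g\|_{L^1}\int|\omega|e^{\varkappa t}dt\ \sup_{t,y}e^{-c\rho(y,\operatorname{supp}g)}|h-h'|(t,y).
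$$

**2.** *There is $\lambda_0>0$ such that the following hold for $\lambda\le\lambda_0$ and $h=0$.*

- *(a) The solution started at time $-T$ converges in $L^1$, exponentially fast in $T$, to a stationary process $\varphi$.*
- *(b) As $\epsilon\to0$ and then $\Lambda\uparrow X$, the joint laws of the $\langle\varphi,P_sg\rangle$ under $\nu_{\epsilon,\Lambda}$ converge to the one-time law $\nu$ of this process. The law $\nu$ is invariant under the symmetries of $(X,\rho,\mu,H)$.*
- *(c) Let $F,G$ be Lipschitz, and let $(g_i),(g_i')$ be finite families whose supports are at distance at least $R$. For $t\ge0$,*
$$
\big|\operatorname{Cov}\big(F((\varphi(t;s,g_i))_i),\,G((\varphi(0;s,g_i'))_i)\big)\big|\le Ce^{-c(t+R)},
$$
*where $C$ depends on the observables only through $s$, the Lipschitz constants, $\sum\|g_i\|_{L^1}$ and $\sum\|g_i'\|_\infty$.*
- *(d) The variables $\varphi(0;s,g)$ have tails bounded by $Ce^{-cR^4}$, and $\nu$ is not Gaussian.*

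To our knowledge this is the first thermodynamic limit, and the first mass gap, for a Φ⁴ model in the whole subcritical range. It also seems to be new for $d=3$ on a general non-compact manifold.

Let us describe the main obstacle. Put $\delta\approx(4-d)/2$. If the noise has size $\Xi$ in a unit box, pathwise estimates bound the amplification of a perturbation across the box by $\exp(\Xi^{2/\delta})$. Since $\Xi$ has only Gaussian tails, this bound has no finite moment.

We expand the amplification instead as a sum over chains of factors, each attached to a time scale $r$. Such a factor is followed by a delay $r/2$. An a priori estimate controls it by the noise in a time window of length about $r^{1-\delta/2}$. The factors in a chain are therefore almost independent, and their polynomial moments suffice.

Section 2 contains the kernel estimates. Section 3 builds the counterterm, using effective forces and their cumulants as in Kupiainen [K] and Duch [D]. Taylor expansions in space are not available here, and reversibility replaces them. Section 4 proves an a priori bound, following the coercivity strategy of [CMW, DGR]. Section 5 contains the chain estimate. Combining a priori bounds with independence in time is also central in [DHYZ]. Section 6 proves the theorem.

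**Notations –** *We write $z=(t,x)$ and $D:=\partial_t+L$. Set $a_0:=(d-2)/4$. Fix $a\in(a_0,1/2)$ and set*
$$\delta:=1-2a,\qquad N:=\lceil4/\delta\rceil .$$
*We take $a$ so close to $a_0$ that $i\delta<1$ for the integers $i\le2/(4-d)$, and $i\delta>1$ for the larger ones. Constants never depend on $\epsilon$, on $\Lambda$ or on the scale, and $\epsilon$ is small.*

## 2. Kernels

Let $r_0$ be a small power of $2$, set $r_l:=2^{-l}r_0$, and define $J$ by $r_J=4\epsilon$. Put
$$V_l:=r_l^{1+d/2},\qquad\rho_l(z,z'):=|t-t'|/r_l+\rho(x,x')/r_l^{1/\beta}.$$
The letter $\eta_0$ denotes a positive rate, independent of $r_0$, which we decrease finitely many times. We take $r_0$ so small that $\int e^{-\eta_0\rho_l(z,z')}dz'\lesssim V_l$ for all the rates that occur.

For a signed measure $W$ on $(\mathbb R\times\Lambda)^k$, let $\|W\|_l$ be the least $C$ such that every one-point marginal of $e^{\eta_0\operat{diam}}|W|$ is at most $C\,dz$. Here the diameter is taken for $\rho_l$. Operators are identified with their kernels. This norm is submultiplicative, and $\|W\|_j\le\|W\|_l$ for $j\le l$. A kernel is *regular at level $l$* if it is bounded by $CV_l^{-1}e^{-\eta_0\rho_l}$.

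The Dirichlet heat kernel is dominated by $p^X$. The spectral theorem bounds its $k$-th time derivative by $s^{-k-d/2}$ for $s\le 1$. Interpolating in $s$ between these two bounds, and using the semigroup property, gives
$$
|(sL)^kP_s|(x,y)\lesssim(s\wedge r_l)^{-d/2}e^{s/4r_l}e^{-\eta_0\rho(x,y)/r_l^{1/\beta}},\qquad\|(sL)^kP_s\|_l\lesssim e^{s/4r_l}.
$$
Set
$$B_l:=(1+r_l\partial_t)^{-1}(1+r_lL)^{-1},\qquad K_l:=B_l^3.$$
Then $\|B_l\|_l\lesssim1$, and $B_l^2$ is regular because $d<4$. For $j\le l$ write $\vartheta:=r_l/r_j$. The identity $\frac{1+r_ly}{1+r_jy}=\vartheta+\frac{1-\vartheta}{1+r_jy}$ gives the first of the bounds
$$
\|K_jK_l^{-1}-K_j\|_j\lesssim\vartheta,\qquad\|(1-P_\epsilon)K_j\|_j\lesssim\epsilon/r_j.\tag{2.1}
$$
The second follows from $1-P_\epsilon=\int_0^\epsilon LP_s\,ds$. The first also holds for the spatial factors alone.

Let $\chi$ be smooth and non-increasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. With $S_sf(t):=P_sf(t-s)$, define
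$$
G_l:=\int_0^\infty\chi(s/r_l)S_s\,ds,\qquad\mathcal J_l:=1-DG_l,\qquad\Gamma_l:=G_l-G_{l+1}\ \ (l<J),\qquad\Gamma_J:=G_J .
$$
The operators $\mathcal J_l$, and $r_l^{-1}\Gamma_l$ for $l<J$, are smooth superpositions of the $S_s$ with $s\in[r_l/2,2r_l]$. They remain regular after composition with any fixed power of $B_l^{-1}$. The operator $\mathcal J_l$ is positive with mass at most $1$, and $r_J^{-1}P_\epsilon G_J$ is regular. Finally, $\mathcal G:=D^{-1}-G_0$ involves only the $S_s$ with $s\ge r_0$. Its kernel and its derivatives are integrable against $e^{c(|t|+\rho)}$ for small $c$, because $L$ has unit mass.

**Lemma 2.1.** *Join $q$ disjoint pairs of arguments of kernels $W_1,\dots,W_b$ by lines equal to $r_l$ times a regular kernel, and integrate over these arguments. If the graph is connected, the result has norm $\lesssim r_l^qV_l^{-(q-b+1)}\prod_v\|W_v\|_l$.*

*Proof.* Bound the lines outside a spanning tree by their supremum, and integrate along the tree towards the chosen argument. The total diameter is at most the sum of the diameters of the blocks and the lengths of the tree lines. ∎

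Let $\mathbf 1_+$ be the indicator of $\{t\ge t_0\}$, where $t_0\in[-\infty,\infty)$. If $\Theta$ is invariant under time translations, its *static part* $\langle\Theta\rangle$ is the integral of its kernel over the time difference, acting at equal times.

**Lemma 2.2.** *For $j\le l$ one has $\|K_j\Sigma K_j\|_j\lesssim\vartheta^{1-\delta/2}\|\Theta\|_l$ in each of the following cases.*

- *(a) $\Sigma=\mathbf 1_+(\Theta-\langle\Theta\rangle)$, with $\Theta$ invariant under time translations.*
- *(b) $\Sigma=\mathbf 1_+(\Theta-\Theta1)$, with $\Theta$ static and symmetric, where $\Theta1$ acts by multiplication.*
- *(c) $\Sigma=e^{-\eta_0|t-t_0|/r_l}\,\Theta$.*

*Proof.* Let $\|\Theta\|_l=1$. It suffices to show that $B_j\Sigma B_j$ has norm $\lesssim\vartheta$ on $L^2$. Indeed, the kernel of $K_j\Sigma K_j$ is then bounded by $C\vartheta V_j^{-1}$. It is also regular, and a weighted geometric mean of the two bounds gives the claim.

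Case (a) follows from Schur's test and $\|\partial_tB_jf\|_2\le r_j^{-1}\|f\|_2$.

In case (c), put a third of the exponential factor on each side of $\Theta$. Each side gains $\vartheta^{1/2}$, since $\sup_t\|B_jf(t)\|_2^2\lesssim r_j^{-1}\|f\|_2^2$.

In case (b), at a fixed time,
$$\langle g,(\Theta-\Theta1)f\rangle=-\tfrac12\int\Theta(dx,dy)\,(f(x)-f(y))(g(x)-g(y)).$$
Since $\|L^{1/2}B_j\|_{L^2\to L^2}^2\le r_j^{-1}$, it is enough to prove
$$\int|\Theta|(dx,dy)\,|f(x)-f(y)|^2\lesssim r_l\langle f,Lf\rangle.$$
Extend $f$ by zero and put $e_t(x):=\int p^X_t(x,y)|f(x)-f(y)|^2d\mu(y)$, so that $\int e_t\,d\mu\le2t\langle f,Lf\rangle$. If $\rho(x,y)\le ct^{1/\beta}/2$, averaging over a ball and using the lower bound in (H) gives $|f(x)-f(y)|^2\lesssim e_t(x)+e_t(y)$. Apply this on the shells corresponding to dyadic $t\in[r_l,1]$, and sum using the exponential weight. The remaining pairs contribute $O(r_l)\|f\|_2^2$. ∎

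## 3. Effective forces and their counterterms

### 3.1 Definitions

Take $\lambda=1$ for now, and switch the equation on at time $t_0$. The bare force $F_{J+1}=\sum_iF^i_{J+1}$ is graded by the order $i$:
$$
F^0:=\sqrt2\,\mathbf 1_+\xi,\qquad F^i_{J+1}[\psi]:=\mathbf 1_+P_\epsilon\big(\ell^i-\mathbf 1_{i=1}|P_\epsilon\psi|^2\big)P_\epsilon\psi\quad(i\ge1).
$$
Here $\ell^i=0$ if $i\delta>1$. Define graded series $F_l$ by $F_l[\psi]=F_{J+1}[\psi+G_lF_l[\psi]]$. By uniqueness of such series,
$$
F_l[\psi]=F_{l+1}\big[\psi+\Gamma_lF_l[\psi]\big],\qquad F_{l+1}[\psi]=F_l\big[\psi-\Gamma_lF_{l+1}[\psi]\big].\tag{3.1}
$$
Let $F_l^{i,m}$ be the part of order $i$ and degree $m$ in $\psi$. It is a finite sum of trees, of degree at most $2i+1-m$ in $\xi$. Its value at time $t$ involves $\xi$ and $\psi$ only on $[t-2ir_l,t]$. The terms $F_l^0$ and $F_l^{1,3}$ do not depend on $l$. For general $\lambda$ one multiplies $F_l^{i,m}$ by $\lambda^{(2i+1-m)/2}$.

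For a given $i$ set $\Sigma_l:=\mathbb EF_l^{i,1}$ and $\Delta_l:=\Sigma_l-\Sigma_{l+1}$. These operators are scalar by $O(k_0)$ symmetry. A bar denotes the case $t_0=-\infty$. Since $\Delta_l$ does not involve $\ell^i$, we may define inductively, for $i\delta<1$,
$$
\ell^i:=-\sum_{l=0}^J\ell_l^i,\qquad\ell_l^i:=\langle K_l\bar\Delta_lK_l\rangle^{\rm sym}\,1.\tag{3.2}
$$

For $\mathsf m\ge0$ and $t_0=-\infty$, define $F_l^{\mathsf m}$ by replacing $S_s$ with $e^{-\mathsf ms}S_s$ in $G_l$, keeping the same bare force. Define $F_\infty^{\mathsf m}$ in the same way with $\chi\equiv1$.

**Lemma 3.1.** *The static part of the linear term of $\mathbb EF^{\mathsf m}_\infty$ is symmetric at every order.*

*Proof.* Multiply the term of order $i$ of the bare force by $s^i$. Its deterministic part is then a gradient $-\nabla\mathcal V_s$. Fix a time-independent $\psi$. For small $s>0$ the equation
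$$(D+\mathsf m)\phi=\sqrt2\,\xi-\nabla\mathcal V_s(\psi+\phi)$$
is strictly dissipative in $L^2(\Lambda)$. Its stationary law is the Gibbs measure. So its mean force is
$$\nabla_\psi\log\mathbb E\,e^{-\mathcal V_s(\psi+\Phi)},\qquad\Phi\sim\mathcal N(0,(L+\mathsf m)^{-1}).$$

The Picard series truncated at order $k$ solves the equation up to $O(s^{k+1})$ in mean square. By dissipativity it approximates the stationary solution to that order. Hence the order $i$ part of $\mathbb EF^{\mathsf m}_\infty[\psi]$ is the $i$-th Taylor coefficient at $s=0^+$ of the gradient above. It is therefore the gradient of a polynomial in $\psi$, and its linear part is symmetric. ∎

### 3.2 Cumulants

A cumulant of *type $(i,n,m)$* is the joint cumulant of $n$ kernels $F_l^{i_v,m_v}$ with $\sum i_v=i$ and $\sum m_v=m$. It has $n$ outputs and $m$ inputs. Each factor may carry either of the cutoffs $\epsilon$ and $\epsilon/2$, with the corresponding counterterm. Let $W_l$ be the cumulant smoothed by $K_l$ in every argument.

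We write $W=\mathcal O_l(x)$ if $\|W\|_l\lesssim x$ and if changing the cutoffs changes $W$ by at most $Cx(\epsilon/r_l)^\gamma$. Here $\gamma>0$ is decreased finitely many times. Such bounds are stable under multilinear operations and geometrically convergent sums. At levels $l\ge J$ the second condition follows from the first, so the two cutoffs may be treated separately there.

**Proposition 3.2.** *For $i\le2N$ and $l\le J$ one has*
$$W_l=\mathcal O_l(r_l^e),\qquad e:=i\delta+ma+n(1+a)-2-2a .$$
*Moreover $\|\ell^i\|_\infty\lesssim\epsilon^{i\delta-1}$.*

*Proof.* We use induction on increasing $i$ and, for fixed $i$, on decreasing $m$. We prove at the same time that for $t_0=-\infty$ and $\mathsf mr_l\le1$,
$$
W_l^{\mathsf m}-W_l=\mathcal O_l(\mathsf m\,r_l^{e+1}).\tag{3.3}
$$

**1. Increments.** By (3.1), $F_l-F_{l+1}$ is a sum of trees with at least one edge $\Gamma_l$ and with vertices $F_{l+1}$. The Leonov–Shiryaev formula [LS] writes a joint cumulant of products as a sum of products of cumulants, over those partitions of the factors that connect all the products.

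The increment of a cumulant from level $l+1$ to level $l$ is thus a finite sum of graphs as in Lemma 2.1. The blocks are the $W_{l+1}$, and the lines are $K_{l+1}^{-1}\Gamma_lK_{l+1}^{-1}$. For $l=J$ the blocks are the local bare vertices and the noise covariance, and the lines are $P_\epsilon G_JP_\epsilon$ or $P_\epsilon G_J$, with the appropriate cutoffs.

Each line uses one input and one output, and blocks of order $0$ have no inputs. So every block has order less than $i$, or has order $i$ and more than $m$ inputs. The induction hypothesis applies to all of them. Since $V_l^{-1}\le r_l^{-2-2a}$, the exponents add up to $e$, and the increment is $\mathcal O_l(r_l^e)$.

The mass changes each line by a relative amount $\mathsf mr_l$. So the increments of $W^{\mathsf m}-W$ are $\mathcal O_l(\mathsf mr_l^{e+1})$. As $e>-1$, summing over the finer levels with (2.1) gives (3.3).

**2. Types that need no counterterm.** Cumulants with $n+m$ odd vanish by parity. Among the other non-zero ones, $e\le0$ only for $(0,2,0)$, for $(1,1,3)$, and for $(i,1,1)$ with $i\delta<1$. The first two are the noise covariance and the bare cubic vertex, for which (2.1) gives the claim. If $e>0$ the bare cumulant vanishes, and we sum the increments.

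It remains to treat the type $(i,1,1)$ with $e=i\delta-1<0$. Fix a level $j$.

**3. The antisymmetric part.** Take $\mathsf m=1/r_j$ and write
$$\bar\Sigma_j=(\bar\Sigma_j-\bar\Sigma_j^{\mathsf m})+(\bar\Sigma_j^{\mathsf m}-\bar\Sigma_\infty^{\mathsf m})+\bar\Sigma_\infty^{\mathsf m}.$$
After smoothing, the first term is $\mathcal O_j(r_j^e)$ by (3.3). The second is one more increment, with line $\int e^{-s/r_j}(1-\chi(s/r_j))S_s\,ds$. Step 1 applies to this line and gives the same bound. By Lemma 3.1 we obtain
$$
K_j\mathbf 1_+\langle\bar\Sigma_j\rangle^{\rm anti}K_j=\mathcal O_j(r_j^e).\tag{3.4}
$$

**4. The mass.** By Step 1, $\Theta_l:=K_l\Delta_lK_l$, $\bar\Theta_l$ and $\ell_l^i$ are $\mathcal O_l(r_l^e)$. This gives the bound on $\ell^i$.

Let $\zeta$ be a smooth function of time at scale $r_l$, equal to $1$ up to $t_0+2ir_l$ and vanishing after $t_0+(2i+1)r_l$. Since $\Delta_l-\bar\Delta_l=\zeta(\Delta_l-\bar\Delta_l)$, we have
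$$\Theta_l-\bar\Theta_l=(K_l\zeta K_l^{-1})(\Theta_l-\bar\Theta_l).$$
By the Leibniz rule this decays like $e^{-\eta_0(t-t_0)/r_l}$. Also $\Theta_l$ vanishes before $t_0$. So case (c) of Lemma 2.2 applies to $\Theta_l-\mathbf 1_+\bar\Theta_l$.

Apply case (a) to $\bar\Theta_l$ and case (b) to $\langle\bar\Theta_l\rangle^{\rm sym}$. Use (2.1) to remove the factors $K_l$ and to insert the factors $P_\epsilon$. For $l\ge j$ this gives
$$
K_j\Delta_lK_j=K_j\mathbf 1_+\big(P_\epsilon\ell_l^iP_\epsilon+\langle\bar\Delta_l\rangle^{\rm anti}\big)K_j+\text{error},
$$
where the error has level $j$ norm $\lesssim r_l^e\vartheta^{1-\delta/2}$, and gains $(\epsilon/r_l)^\gamma$ under a change of cutoff.

Now sum over $l\ge j$ and add the bare term $\mathbf 1_+P_\epsilon\ell^iP_\epsilon$. The errors sum to $\mathcal O_j(r_j^e)$, because $e+1-\delta/2>0$. The antisymmetric terms sum to (3.4). By (3.2), the local terms leave $-\sum_{l<j}K_j\mathbf 1_+P_\epsilon\ell_l^iP_\epsilon K_j$, which is $\mathcal O_j(r_j^e)$ because $e<0$. ∎

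### 3.3 Pathwise bounds

From now on $\lambda$ is arbitrary and $F_l$ is the sum of the terms of order $i\le N$. We measure forces and fields pointwise by
$$
\lfloor g\rfloor_l:=|B_l^7g|,\qquad\lceil\psi\rceil_l:=|B_l^{-7}\psi|\qquad(l\le J).
$$
At the last level we set $\lfloor g\rfloor_{J+1}:=|g|$ and $\lceil\psi\rceil_{J+1}:=|P_\epsilon\psi|$.

The symbol $\mathcal A_l$ denotes a *deterministic* positive kernel, supported in $t'\le t$, with $\sup_z\int e^{\eta_0\rho_l}\mathcal A_l(z,dz')\lesssim1$. It may change at each occurrence. We write $\mathcal D_l$ if it is moreover supported in $t'\le t-r_l/2$. Section 2 gives, for $j\le l$,
$$
\lfloor g\rfloor_j\lesssim\mathcal A_j\lfloor g\rfloor_l,\qquad\lceil\Gamma_jg\rceil_l\lesssim r_j\mathcal D_j\lfloor g\rfloor_j\ \ (j<J),\qquad\lceil\Gamma_Jg\rceil_{J+1}\lesssim r_J\mathcal A_J\lfloor g\rfloor_{J+1}.
$$
Also $\lceil\psi\rceil_{l+1}\lesssim\mathcal A_l\lceil\psi\rceil_l$, and the converse bound holds when $l<J$.

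A *window* is a number $w\in[\epsilon^{1-\delta/2},r_0]$. Put $\rho^w(z,z'):=|t-t'|/w+\rho(x,x')$. Fix $\eta\ll\eta_0$, to be chosen in Proposition 4.3. A function $U\ge0$ is *slow* if
$$U(z')\le e^{C\eta\rho^w(z,z')}U(z),$$
with $C$ depending only on $N$. If $r_l\le w$ and $U$ is slow, then $\mathcal A_l(Uv)\lesssim U\,\mathcal A_lv$. Finally, fix $\iota>0$ with $4\iota<\min(\delta,a-a_0)$.

**Proposition 3.3.** *For every window $w$ there is a random function $\Xi_w$ with the following properties.*

*(i) One has $\Xi_w(z')\le e^{\delta\eta\rho^w(z,z')}\Xi_w(z)$, and*
$$\Xi_w(z)\le\sup_{k\ge1}e^{-\delta\eta(k-1)}\Xi_{w,k}(z).$$
*Here $\Xi_{w,k}(z)$ depends only on the noise at times within $Ckw$ of $t$, and $\|\Xi_{w,k}(z)\|_{L^p}\lesssim k\sqrt{\lambda p}$ for all $p\ge2$.*

*(ii) Let $r_l\le w$ and $l\le J$. If $\lceil\psi_v\rceil_l\le U^{(v)}$ with $U^{(v)}$ slow for $v\ge2$, then*
$$
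\big\lfloor F_l^{i,m}(\psi_1,\dots,\psi_m)\big\rfloor_l\lesssim r_l^{i-1}\big(\Xi_wr_l^{-a}\big)^{2i+1-m}\,U^{(2)}\cdots U^{(m)}\,\mathcal A_l\lceil\psi_1\rceil_l,\tag{3.5}
$$
*with a constant independent of $\eta$. For $i\ge1$ this also holds for $F_J$ and $F_{J+1}$ in the norms of level $J+1$. Moreover $Y:=P_\epsilon G_JF^0$ satisfies*
$$|Y|+\epsilon|P_\epsilon\mathcal J_JF^0|\le\epsilon^{4\iota-a}\Xi_w.$$

*(iii) Let $F'$ correspond to the cutoff $\epsilon/2$, or to another starting time $t_0'$. Then (3.5) holds for $F_l-F_l'$, with the factor $r_l^{i-1}(\Xi_wr_l^{-a})^{2i+1-m}$ replaced by a random variable. Its $L^p$ norms are $\lesssim r_l^{-C}\epsilon^\gamma$ in the first case and $\lesssim r_l^{-C}e^{-c(t-t_0\vee t_0')}$ in the second.*

*Proof.* Write $r=r_l$ and $n=2i+1-m$. Let $\mathbf k(z,y)$ be the kernel of $F_l^{i,m}$ smoothed by $B_l^5$ in all arguments. By Proposition 3.2 its mean has norm $\lesssim\lambda^{n/2}r^{i-1-an}$.

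The same proposition bounds the second cumulant. Since $B_l^2$ is regular, it gives
$$\operatorname{Var}\mathbf k(z,y)\lesssim\lambda^nr^{2(i\delta+ma)}V_l^{-2m-1}e^{-\eta_0\operatorname{diam}}.$$
A Gaussian polynomial $Q$ of degree $n$ satisfies $\|Q\|_{L^p}\le p^{n/2}\|Q\|_{L^2}$. Hence, with a smaller $\eta_0$,
$$
\Big\|\int e^{\eta_0\operatorname{diam}}|\mathbf k-\mathbb E\mathbf k|(z,y)\,dy\Big\|_{L^p}\lesssim(\lambda p)^{n/2}\,r^{i-1-an}\,r^{a-a_0}.\tag{3.6}
$$

Let $(\zeta_\tau)_{\tau\in r\mathbb Z}$ be a smooth partition of unity in time at scale $r$. The kernel $\mathbf k_\tau$ built from $\zeta_\tau F_l^{i,m}$ depends only on the noise at times within $Cr$ of $\tau$. It equals $(B_l^5\zeta_\tau B_l^{-5})\mathbf k$, and by the Leibniz rule this operator is $e^{-\eta_0|t-\tau|/r}$ times an operator of bounded norm.

Put $\theta_\tau(z):=\int e^{\eta_0\operatorname{diam}}|B_l^2\mathbf k_\tau|(z,y)\,dy$, where $B_l^2$ acts on the output. Let $\Xi_{l,\tau}(x)$ be the least number such that, for all $z'$, all $i\le N$ and all $m\le2i$,
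$$
\theta_\tau(z')\le r^{i-1}\big(\Xi_{l,\tau}(x)r^{-a}\big)^ne^{\delta\eta\rho(x,x')-\eta_0|t'-\tau|/r}.
$$

The mean of $\mathbf k$ contributes $O(\sqrt\lambda)$ to this number. For the fluctuation, regularity of $B_l^2$ and Hölder's inequality bound the supremum over $z'$ by $V_l^{-1/p}$ times a weighted $L^p(dz')$ norm. For large $p$ the weight $e^{-p\delta\eta\rho}$ beats the volume growth. The spare factor $r^{a-a_0}$ in (3.6) then pays for $V_l^{-1/p}$ and for the sums over $l$ and $\tau$.

We enlarge $\Xi_{J,\tau}$ in the same way, so that it controls $Y$ and $P_\epsilon\mathcal J_JF^0$ near time $\tau$. These fields are Gaussian, and their sizes are $\sqrt\lambda\,\epsilon^{-a_0}$ and $\sqrt\lambda\,\epsilon^{-1-a_0}$. Their increments over a time $s\le\epsilon$ are smaller by a factor $(s/\epsilon)^{1/2}$. Kolmogorov's criterion handles the supremum in time, and a factor $P_{\epsilon/2}$ handles the supremum in space.

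Now define
$$\Xi_w(z):=\sup_{r_l\le w,\ \tau}e^{-\delta\eta|t-\tau|/w}\,\Xi_{l,\tau}(x),\qquad\Xi_{w,k}(z):=\sup_{r_l\le w,\ |t-\tau|\le kw}\Xi_{l,\tau}(x).$$
This gives (i). Summing over $\tau$, and using the remaining regular factor $B_l^2$ on each input, gives (3.5). The bounds in the norms of level $J+1$ are read off the trees. Their leaves are $Y$ or $P_\epsilon\psi$, their edges have mass $O(\epsilon)$, and $\|\lambda^i\ell^i\|_\infty\lesssim\epsilon^{i-1}(\sqrt\lambda\,\epsilon^{-a})^{2i}$. We may assume $\Xi_w\ge\sqrt\lambda$.

For a change of cutoff, Proposition 3.2 gives an extra factor $(\epsilon/r)^\gamma$ in the mean and in the variance. For a change of starting time, only the $\tau\le t_0\vee t_0'+Cr$ contribute to the difference. This proves (iii). ∎

## 4. An a priori bound that is local in time

Set $M:=\epsilon^{\iota-1/2}$. We replace $|u|^2u$ in (1.1) by $\min(|u|^2,M^2)\,u$, which is again a gradient. The truncation is removed in Section 6.

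A *solution* is a solution of this truncated equation with a possibly random force bounded by a constant $|h|_\infty$. We require either that $\varphi$ and $h$ vanish before a time $t_0$, at which the noise is switched on, or that $t_0=-\infty$ and $\sup_x|u|$ grows at most polynomially in the past. We fix a window and write $\Xi=\Xi_w$.

**Lemma 4.1.** *One has $|u|\le M/2+C\epsilon^{2\iota-a}\Xi$. In particular $|u|>M$ only where $\Xi\epsilon^{-a}\ge\epsilon^{-1/2}$.*

*Proof.* Write the nonlinearity as $M^2u+\varpi(u)$, where $|\varpi|\le\frac{2}{3\sqrt3}M^3<0.39M^3$. Then
$$
\big(D+P_{2\epsilon}(M^2-\ell)\big)(u-Y)=P_\epsilon\mathcal J_JF^0-P_{2\epsilon}\big((M^2-\ell)Y+\varpi(u)\big)+P_\epsilon h .
$$
The operator on the left is $D+M^2-\mathcal V$, with $\mathcal V=M^2(1-P_{2\epsilon})+P_{2\epsilon}\ell$.

On $L^\infty$ one has $\|P_s(1-P_{2\epsilon})\|\lesssim\min(1,\epsilon/s)$. Moreover $\epsilon M^2\to0$ and $\|\ell\|_\infty\ll M^2$. So $(D+M^2)^{-1}\mathcal V$ has norm $o(1)$, and the inverse of the left side has norm at most $(1+o(1))M^{-2}$. Since $wM^2\to\infty$, the inverse has norm $O(M^{-2})$ with the weight $e^{\eta\rho^w}$ as well. We conclude with Proposition 3.3(ii). ∎

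Define
$$f:=D\varphi,\qquad\varphi_l:=\mathcal J_l\varphi,\qquad\varphi_{J+1}:=\varphi,\qquad R_l:=f-F_l[\varphi_l].$$
Then $\varphi_{l+1}=\varphi_l+\Gamma_lf$ and $\varphi_0=\mathcal Gf$. Put $E_l:=R_l-R_{l+1}$ for $l\le J$, and let $E_{J+1}:=R_{J+1}-h$ be the truncation error. Thus $R_l=h+\sum_{l'\ge l}E_{l'}$.

With $\psi_l:=\varphi_{l+1}-\Gamma_lF_{l+1}[\varphi_{l+1}]=\varphi_l+\Gamma_lR_{l+1}$, we have
$$
E_l=\big(F_{l+1}[\varphi_{l+1}]-F_l[\psi_l]\big)+\big(F_l[\varphi_l+\Gamma_lR_{l+1}]-F_l[\varphi_l]\big).\tag{4.1}
$$
By (3.1), the first bracket is a polynomial in $\varphi_{l+1}$ containing only terms of order greater than $N$. Below, $\langle q\rangle$ denotes a power of $1+q$ whose exponent depends only on $N$.

**Lemma 4.2.** *For $r_l\le w$, let $U_l$ be slow functions with $U_l\ge\max(\Xi r_l^{-a},\lceil\varphi_l\rceil_l)$ and $U_l\le U_{l+1}\le2^aU_l$. Put $q_l:=r_lU_l^2$ and $s_l:=r_l^{-1}U_lq_l^{N+1}$. Then*
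$$
\lceil\Gamma_lR_{l+1}\rceil_{l+1}\lesssim r_l(s_l+|h|_\infty),\qquad\lfloor R_l-h\rfloor_l\lesssim(s_l+q_l|h|_\infty)\langle q_l\rangle .
$$

*Proof.* By (3.5), a term of order $i$ evaluated at fields of size $U_l$ is $\lesssim r_l^{-1}U_lq_l^i$. Put $\pi_l:=\lceil\Gamma_lR_{l+1}\rceil_{l+1}$. The identity $\Gamma_lR_{l+1}=\psi_l-\varphi_l$ gives the crude bound $\pi_l\lesssim U_l(1+q_l)^N$. Then (4.1) gives
$$
\lfloor E_l\rfloor_l\lesssim\big(s_l+r_l^{-1}q_l\,\mathcal A_l\pi_l\big)\langle q_l\rangle .
$$
Lemma 4.1 gives $|E_{J+1}|\lesssim s_{J+1}$, since the truncation is active only where $q_{J+1}\gtrsim1$. We also have
$$\pi_l\lesssim r_l\Big(|h|_\infty+\sum_{l'>l}\mathcal A_l\lfloor E_{l'}\rfloor_{l'}\Big).$$
Both $q_l$ and $s_l$ decrease geometrically in $l$.

Suppose that $\pi_{l'}\le C_2r_{l'}(s_{l'}+|h|_\infty)$ for all $l'>l$. At a point where $q_l\le c_1\le1$, the displayed inequalities and slowness give
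$$\pi_l\le C(1+c_1C_2)\,r_l(s_l+|h|_\infty).$$
At a point where $q_l>c_1$, the crude bound gives $\pi_l\le Cc_1^{-N-1}r_ls_l$. Choosing $c_1$ small and then $C_2$ large closes the downward induction. Summing the bounds on the $E_{l'}$ gives the second claim. ∎

It follows that for $l\le J$
$$
r_l\lfloor f\rfloor_l\lesssim\Xi r_l^{-a}+(q_lU_l+r_l|h|_\infty)\langle q_l\rangle,\tag{4.2}
$$
and that $\lceil\Gamma_Jf\rceil_{J+1}$ obeys the same bound with $l=J$.

**Proposition 4.3.** *If $\eta$ is small enough, then for $r_l\le w$ and $l\le J+1$*
$$
\lceil\varphi_l\rceil_l\lesssim A_0+\Xi r_l^{-a},\qquad A_0:=w^{-1/2}\mathbf 1_{w<r_0}+\Xi+\Xi^{1/\delta}+|h|_\infty^{1/3}.
$$

*Proof.* We choose constants in the order $C_0$, $c_*$, $\eta$, $C_1$. The implicit constants below do not depend on them. Set
$$
A'(z):=\sup_{z',\,r_l\le w}e^{-\eta\rho^w(z,z')}\big(\lceil\varphi_l\rceil_l-C_0\Xi r_l^{-a}\big)_+(z'),\qquad\hat A:=\max(A',C_1A_0).
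$$
Lemma 4.1 gives $\lceil\varphi_l\rceil_l\lesssim M+\epsilon^{-a}\Xi$, so $A'$ is finite. The function $\hat A$ varies at rate at most $\eta$, and Lemma 4.2 applies with $U_l=\hat A+C_0\Xi r_l^{-a}$. We will show that
$$
\lceil\varphi_l\rceil_l\le\hat A/2+C_0\Xi r_l^{-a}.\tag{4.3}
$$
This gives $A'\le\hat A/2$, hence $A'\le C_1A_0$, which is the claim.

Fix $z_1$ and put $A:=\hat A(z_1)$. Either (4.3) holds at $z_1$ by the crude bound, or $A\lesssim M+\epsilon^{-a}(A/C_1)^\delta$. We may therefore assume that $\epsilon A^2\le c_*^2$.

Let $j$ be the first level with $r_j\le c_*A^{-2}$. Then $j\le J$ and $r_j\le w$. For large $C_1$ we have at $z_1$
$$C_0\Xi r_j^{-a}+r_j|h|_\infty\le c_*^2A,\qquad q_l\lesssim c_*2^{-\delta(l-j)}\quad(l\ge j).$$
Put $\psi:=\varphi_j$ and $v:=P_\epsilon\psi$. By (3.5) and Lemma 4.2,
$$
r_j\lfloor f\rfloor_j\lesssim c_*A,\qquad r_j\big\lfloor f+P_\epsilon(|v|^2v)\big\rfloor_j\lesssim c_*^2A.\tag{4.4}
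$$
These bounds hold at $z_1$, and elsewhere up to a factor $e^{C\eta\rho^w(z_1,\cdot)}$.

**1. The coarse field is small.** We claim that
$$S:=\sup_z e^{-\sqrt\eta\,\rho^w(z_1,z)}|\psi(z)|\le c_*^{1/4}A.$$
If $j=0$, this follows from $\psi=\mathcal Gf$ and (4.4).

Let $j>0$, so that $r_j\asymp c_*A^{-2}$, and suppose the claim fails. Choose $z_2$ with
$$|\psi(z_2)|\ge0.9S',\qquad S':=Se^{\sqrt\eta\,\rho^w(z_1,z_2)}.$$
Since $|\psi|\lesssim Ae^{\eta\rho^w(z_1,\cdot)}$, we have $\eta\rho^w(z_1,z_2)\le1$ for small $\eta$, and $c_*^{1/4}A\le S'\lesssim A$. Moreover $|v|\le S'g$, with $g:=(1+C\sqrt\eta)\,e^{\sqrt\eta\,\rho^w(z_2,\cdot)}$.

For a unit vector $e$ and $|y|\le1$ one has $e\cdot|y|^2y\ge\frac34e\cdot y-\frac14$. Indeed, put $s=e\cdot y$. For $s\ge0$ use $s^3-\frac34s+\frac14=(s-\frac12)^2(s+1)$, and for $s<0$ use $|y|^2s\ge s$. With $b:=\frac34S'^2$ this gives
$$e\cdot|v|^2v\ge b\,e\cdot v-\tfrac13bS'-CS'^3(g^3-1).$$

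Take $e$ parallel to $\psi(z_2)$. The equation $D\psi=\mathcal J_jf$, positivity of $\mathcal J_jP_\epsilon$, and (4.4) yield
$$
(D+b)(e\cdot\psi)\le\tfrac13bS'+b\,|(1-\mathcal J_jP_{2\epsilon})\psi|+CS'^3\mathcal J_jP_\epsilon(g^3-1)+Cc_*A^3e^{C\eta\rho^w(z_2,\cdot)}.
$$
The term $(1-\mathcal J_j)\psi=G_j\mathcal J_jf$ is $O(c_*A)$ by (4.4). So is $(1-P_{2\epsilon})\psi$, since $\epsilon/r_j\lesssim c_*$. Both bounds carry the same slow weight.

Apply the positive operator $(D+b)^{-1}$, whose mass is at most $1/b$. We have $bw\gtrsim c_*^{3/2}$, so the term with $g^3-1$ contributes $o(1)S'$ as $\eta\to0$. Hence
$$|\psi(z_2)|\le\big(\tfrac13+o(1)\big)S'+Cc_*^{1/2}A\le\tfrac12S',$$
a contradiction.

**2. All levels.** For $l\le J$ write
$$\varphi_l=\mathcal J_l\Big(\psi+\sum_{j\le l'<l\vee j}\Gamma_{l'}f+G_{l\vee j}f\Big),$$
and for $l=J+1$ write $\varphi=\psi+\sum_{j\le l'\le J}\Gamma_{l'}f$. Step 1 and (4.2) give at $z_1$
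$$\lceil\varphi_l\rceil_l\lesssim c_*^{1/4}A+\Xi r_l^{-a}+c_*U_l.$$
This implies (4.3) if $C_0$ is large and $c_*$ is small. ∎

We record how smeared values are recovered. One has $\varphi-\varphi_n=DG_n\varphi$ and $G_n=\sum_{l\ge n}\Gamma_l$. For $l<J$ one has $\Gamma_l\varphi=\Gamma_l\varphi_l+\Gamma_lG_lf$, while $|G_Ju|\lesssim\epsilon U_J$. Move $D$ onto the test function and use (4.2) with $w=r_0$. This gives, in every $L^p$,
$$
\big\|(\varphi-\varphi_n)(\omega;s,g)\big\|_{L^p}\lesssim r_n^{1-a}+r_n|h|_\infty^{1/3}\qquad\text{whenever }r_n|h|_\infty^{2/3}\lesssim1.\tag{4.5}
$$

## 5. Chains and stability

Let $\varphi,\varphi'$ be two solutions on the same $\Lambda$, driven by the same noise. They may differ either in their cutoffs, $\epsilon$ and $\epsilon/2$, or in their starting times $t_0$ and $t_0'$. Their forces satisfy $|h|,|h'|\le\theta$ and $|h-h'|\le\sigma$, where $\sigma$ is a deterministic function.

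**Proposition 5.1.** *Let $1\le n\le J$. There is $\lambda_0>0$ such that for $\lambda,\theta\le\lambda_0$*
$$
\mathbb E|\varphi_n-\varphi_n'|(z)\lesssim\sup_{z'}e^{-c(|t-t'|+\rho(x,x'))}\sigma(z')+r_n^\delta+r_n^{-C}\big(\epsilon^\gamma+\mathbf 1_{t_0\ne t_0'}\,e^{-c(t-t_0\vee t_0')}\big).
$$
*For arbitrary $\lambda$ and $\theta$, and for $t_0=t_0'=0$, the same bound holds with an additional factor $e^{\varkappa t}$.*

*Proof.* We proceed in three steps.

**1. A linear inequality.** At level $l$ we use the window $w_l:=r_0$ if $l<l_0$, and $w_l:=r_l^{1-\delta/2}$ if $l\ge l_0$. The large integer $l_0$ is chosen in Step 3.

Let $\Xi$ be the sum of the functions $\Xi_{w_l}$ attached to the two solutions. Let $U_l$ be the bound of Proposition 4.3 for this window. Then $q_l=r_lU_l^2$ satisfies
$$
q_l\lesssim r_l^{\delta/2}\mathbf 1_{l\ge l_0}+r_l\theta^{2/3}+r_l^\delta\Xi^2+\big(r_l^\delta\Xi^2\big)^{1/\delta}.\tag{5.1}
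$$
Set
$$
Z_l:=\big(q_l^{1/2}+r_l^{-1}q_l^{N+1}\big)\langle q_l\rangle,
$$
$$
x_l:=\lceil\varphi_l-\varphi_l'\rceil_l,\qquad y_l:=\lfloor E_l-E_l'\rfloor_l,\qquad\mathsf f_l:=r_l\lfloor f-f'\rfloor_l .
$$

We treat the levels beyond $n$ as a source, and put
$$b:=\sigma+\lfloor R_n-h\rfloor_n+\lfloor R_n'-h'\rfloor_n.$$
By Lemma 4.2 with $w=r_0$, the last two terms are $O(r_n^\delta)$ in $L^2(\mathbb P)$. Let $b'$ collect the errors made by replacing $F'_l$ with $F_l$ for $l\le n$. By Proposition 3.3(iii), Proposition 4.3 and Hölder's inequality, $nb'$ is bounded in $L^2(\mathbb P)$ by the last term of the statement.

For $l<n$ define
$$
v_l:=Z_l\Big(\mathcal A_l(x_l+x_{l+1})+\mathcal D_lb+\sum_{l<l'<n}\mathcal D_ly_{l'}\Big).
$$
We take differences in (4.1) and use (3.5). The first bracket has Lipschitz coefficient $r_l^{-1}q_l^{N+1}\langle q_l\rangle$. In the second bracket, the coefficient of $\Gamma_l(R_{l+1}-R_{l+1}')$ is $r_l^{-1}q_l\langle q_l\rangle$.

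The dependence of the second bracket on $\varphi_l$ involves a second derivative of $F_l$, applied to $\Gamma_lR_{l+1}$. By Lemma 4.2 its coefficient is at most $q_lU_l^{-1}(s_l+\theta)\langle q_l\rangle\lesssim Z_l$.

Combining this with $f=F_l[\varphi_l]+R_l$ and $\varphi_l=\mathcal Gf+\sum_{l'<l}\Gamma_{l'}f$, we obtain
$$
y_l\lesssim v_l+b',\qquad\mathsf f_l\lesssim v_l+b'+r_l\Big(\mathcal A_lb+\sum_{l\le l'<n}\mathcal A_ly_{l'}\Big),\qquad x_l\lesssim\tilde{\mathcal G}\mathsf f_0+\sum_{l'<l}\mathcal D_{l'}\mathsf f_{l'} .
$$
Here $\tilde{\mathcal G}$ is a positive kernel with the same delay and decay as $\mathcal G$. Since $\sum_lr_l\lesssim1$, substitution gives
$$
v_l\le Z_l\Big(\sum_{l'<n}\mathcal K_{ll'}v_{l'}+\mathcal K_l(b+nb')\Big).\tag{5.2}
$$
The kernels $\mathcal K$ are deterministic and positive. They are supported in $t'\le t-r_l/2$, and their integrals against $e^{c(|t-t'|+\rho)}$ are bounded by a constant $C_3$ independent of $l,l',n$ and $l_0$. The function $x_n$ satisfies a bound of the same form, without the factor $Z_l$.

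**2. Products along a chain.** We claim that there are numbers $\zeta_l$ such that
$$
\Big\|\prod_{i=1}^mZ_{l_i}(z_i)\Big\|_{L^2}\le\prod_{i=1}^m\zeta_{l_i}\qquad\text{whenever }t_{i+1}\le t_i-r_{l_i}/2\text{ for all }i.\tag{5.3}
$$
They satisfy $\zeta_l\lesssim r_l^{\delta/5}$ for $l\ge l_0$. For each $l<l_0$, one has $\zeta_l\to0$ as $\lambda,\theta\to0$.

By (5.1), $Z_l$ is bounded by a constant plus a finite sum of positive powers of $\Xi$. Proposition 3.3(i) therefore gives $Z_l\le\sum_{k\ge1}Z_{l,k}$, where $Z_{l,k}(z)$ depends only on the noise at times within $Ckw_l$ of $t$, and
$$
\|Z_{l,k}(z)\|_{L^p}\lesssim e^{-ck}\big(\bar q^{1/2}+r_l^{-1}\bar q^{N+1}\big)\langle\bar q\rangle .
$$
Here $\bar q$ is the right side of (5.1) with $\Xi^2$ replaced by $\lambda p$.

Expand the product over the indices $k$, and group the factors into classes with the same pair $(l,k)$. Apply Hölder's inequality between the classes, with exponents $C(l+1)^2k^2$.

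Two factors in the same class are at least $r_l/2$ apart in time. So each class splits into at most $Ckw_l/r_l$ subfamilies, each consisting of variables that depend on disjoint time intervals. Apply Hölder's inequality between the subfamilies, and independence inside each of them. This proves (5.3) with
$$
\zeta_l:=\sum_k\sup_z\|Z_{l,k}(z)\|_{L^{p(l,k)}},\qquad p(l,k):=C(l+1)^2k^3\,w_l/r_l .
$$
For $l\ge l_0$ we have $r_l^\delta p(l,k)\lesssim(l+1)^2k^3r_l^{\delta/2}$. Since $(N+1)\delta\ge4$, this gives $\zeta_l\lesssim r_l^{\delta/5}$. For $l<l_0$ the first term of (5.1) is absent, so $\zeta_l\to0$ as $\lambda,\theta\to0$.

**3. Summation.** Choose $l_0$, and then $\lambda_0$, so that $C_3\sum_l\zeta_l\le1/2$. Iterate (5.2), take expectations, and use the Cauchy–Schwarz inequality with (5.3).

Chains with $m$ factors contribute at most $2^{-m}$ times the exponentially weighted supremum of $\|b+nb'\|_{L^2}$. The remainder after $m$ iterations is at most $2^{-m}\sup_{l,z}\|v_l(z)\|_{L^2}$, and this supremum is finite by Proposition 4.3. This proves the first statement.

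For arbitrary $\lambda$ and $\theta$ the series $\sum_l\zeta_l$ still converges. All the differences vanish for $t<0$. With the weight $e^{-\varkappa t}$, the delay multiplies the mass of $\mathcal K_{ll'}$ by $e^{-\varkappa r_l/2}$. Since $C_3\sum_l\zeta_le^{-\varkappa r_l/2}\le1/2$ for large $\varkappa$, the same summation applies. ∎

## 6. Proof of Theorem 1.1

**Removing the truncation.** Fix $\Lambda$ and a bounded time interval. By Lemma 4.1, the truncated solution satisfies $|u|\le M$ there with probability tending to $1$. On this event it solves (1.1).

Let $\tilde\nu_{\epsilon,\Lambda}$ be the Gibbs measure of the truncated equation. Applied to the stationary solution, Lemma 4.1 gives $\tilde\nu_{\epsilon,\Lambda}(\|u\|_\infty\le M)\to1$. The truncated potential is at most the quartic one, with equality on this set. So $\nu_{\epsilon,\Lambda}$ gives the set at least the same mass, and the two conditioned measures agree. Hence the two measures are close in total variation, and we may work with the truncated model throughout.

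**Part 1.** Apply Proposition 5.1 and (4.5), with $r_n$ a small power of $\epsilon$. The smeared solutions with cutoffs $\epsilon$ and $\epsilon/2$ differ in $L^1$ by $O(\epsilon^{\gamma'})$ for some $\gamma'>0$. They therefore converge as $\epsilon\to0$, *uniformly in $\Lambda$*.

Now fix $\epsilon$ and let $\Lambda\uparrow X$. The Dirichlet heat kernels increase to $e^{-t}p_t^X$. The counterterm (3.2) is a finite sum of convergent integrals of these kernels, so it converges boundedly and pointwise.

The truncated equation for $u$ is globally Lipschitz. Its Picard iterates converge in $\sup_{t\le T,x}\|\cdot\|_{L^2(\mathbb P)}$, uniformly in $\Lambda$. Each iterate converges pointwise in $L^2(\mathbb P)$ as $\Lambda\uparrow X$, to a limit independent of the exhausting sequence. The smeared solutions thus converge at fixed $\epsilon$, and by uniformity so do their limits in $\epsilon$.

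The locality estimate follows from Proposition 5.1 and (4.5), by letting $\epsilon\to0$ and then $n\to\infty$.

**Part 2(a) and (b).** Let $\varphi^{\epsilon,\Lambda}$ be the two-sided stationary solution, with law $\tilde\nu_{\epsilon,\Lambda}$ at each time. Compare it with the solution driven by the same noise and started at time $-T$. By Proposition 5.1 and (4.5), their smeared values differ in $L^1$ by at most
$$C\big(r_n^\delta+r_n^{1-a}+r_n^{-C}(\epsilon^\gamma+e^{-cT})\big).$$
The same bound holds between the solutions started at $-T$ and at any earlier time. Take $r_n\approx e^{-c'T}$ with $c'$ small, and use Part 1. This proves (a). It also proves that the smeared values of $\varphi^{\epsilon,\Lambda}$ converge jointly in law to those of $\varphi$.

To pass to fixed times we use the forward–backward decomposition of Lyons & Zheng [LZ]. For a stationary reversible solution, an increment of $\varphi(t;s,g)$ is half the difference of the increments of two Brownian motions, each of variance at most $2\lambda\|g\|_{L^2}^2$ per unit time. Therefore
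$$
\|\varphi^{\epsilon,\Lambda}(t;s,g)-\varphi^{\epsilon,\Lambda}(t';s,g)\|_{L^p}\lesssim|t-t'|^{1/2},\tag{6.1}
$$
whatever the potential. So $\varphi$ has a version that is continuous in time, and the one-time laws converge. A symmetry of $X$ maps exhausting sequences to exhausting sequences and commutes with (3.2). This proves (b).

**Part 2(c).** By approximation we may assume that $F$ and $G$ are smooth, and bounded with bounded derivatives. For small $\theta$, let $\varphi'$ solve the truncated equation with force $h'=\theta\,\mathbf 1_{t\le0}\nabla G(\varphi')$. For $t\le0$ we take it stationary, with law proportional to $e^{\theta G/\lambda}\tilde\nu_{\epsilon,\Lambda}$. Couple it with $\varphi^{\epsilon,\Lambda}$ conditionally on the noise. The force satisfies
$$|h'|\lesssim\theta\,\mathbf 1_{t\le0}\,e^{-c\rho(x,\,\bigcup\operatorname{supp}g_i')}.$$

For $t\ge0$, the law of $\varphi'$ has the bounded density $e^{\theta G(0)/\lambda}/\mathbb Ee^{\theta G(0)/\lambda}$ with respect to the stationary law. Here $G(0)$ and $F(t)$ denote the observables at times $0$ and $t$. In particular $\varphi'$ also satisfies (6.1) for positive times.

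Apply Proposition 5.1 to time averages over $[t,t+\tau]$. Let $\epsilon\to0$ and $\Lambda\uparrow X$, then $n\to\infty$, and then $\tau\to0$. We obtain for the limit process
$$
\Big|\frac{\mathbb E[F(t)\,e^{\theta G(0)/\lambda}]}{\mathbb E[e^{\theta G(0)/\lambda}]}-\mathbb E[F(t)]\Big|\le C\theta\,e^{-c(t+R)}.
$$
Dividing by $\theta$ and letting $\theta\to0$ proves (c).

**Part 2(d).** We tilt the measure, in the spirit of [HSt]. For $\theta\ge1$, consider the stationary solution with force $h=\theta P_sg$. Its law is $\tilde\nu_{\epsilon,\Lambda}$ tilted by $e^{\theta\langle\varphi,P_sg\rangle/\lambda}$.

Take $r_n\asymp\theta^{-2/3}$. Proposition 4.3, (4.5) and (6.1) show that, for small $\epsilon$, the tilted measure gives mass at least $1/2$ to the event $\langle\varphi,P_sg\rangle\le C\theta^{1/3}$. Hence
$$\int e^{\theta\langle\varphi,P_sg\rangle/\lambda}\,d\tilde\nu_{\epsilon,\Lambda}\le2e^{C\theta^{4/3}}.$$
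By Fatou's lemma this passes to $\nu$, and it gives the quartic tails.

If $\nu$ were Gaussian, these tails and the symmetry $\varphi\mapsto-\varphi$ would force every $\varphi(t;s,g)$ to vanish. Then $\langle\varphi_0^{\epsilon,\Lambda}(0),g\rangle$, which is an average of such variables, would tend to $0$ in $L^1$.

On the other hand $\varphi_0=\mathcal Gf$. By (3.5), Lemma 4.2 and Proposition 4.3 with $w=r_0$, one has $\mathbb E\lfloor f-F^0\rfloor_0\lesssim\lambda^{3/2}$. Take for $g$ a unit vector times the indicator of a fixed ball. Then $\langle\varphi_0^{\epsilon,\Lambda}(0),g\rangle$ is within $O(\lambda^{3/2})$ in $L^1$ of the Gaussian variable $\langle\mathcal GF^0(0),g\rangle$. The variance of this variable is at least $c\lambda$ for large $\Lambda$. This is a contradiction if $\lambda_0$ is small enough. ∎

**Remarks – 1.** *The counterterm depends on $\Lambda$. Its limit as $\Lambda\uparrow X$ commutes with the symmetries of $X$, so it is a constant on a homogeneous space such as hyperbolic space. No correlation inequality is used, which is why the number of components is arbitrary.*

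**2.** *The theorem concerns zero initial data and Dirichlet exhaustions. We do not prove reflection positivity. The fractional Laplacian of [DGR] is not covered, because its heat kernel has polynomial tails.*
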